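# Quantum noncondensate particles near the superfluid to Mott insulator transition: an infrared bound for the Bose–Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground-state momentum distribution $n(k)$ of noncondensate particles in the Bose–Hubbard model in dimension $d\ge3$, without truncating the occupation numbers or making a harmonic approximation. We prove the pointwise bound $n(k)\le C/|k|$ in the thermodynamic limit at every point of the mean-field superfluid region, provided the coordination number exceeds a finite threshold. For nearest-neighbor hopping in three dimensions we prove that the same bound follows, at any coupling and filling, from a much weaker estimate on a finite range of length scales. The proof does not use reflection positivity. Combined with known lower bounds, it puts the distinction between quantum ($|k|^{-1}$) and thermal ($|k|^{-2}$) noncondensate particles on a rigorous footing. Implications for time-of-flight images are discussed.

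## I. Introduction

Time-of-flight (TOF) images of bosons in an optical lattice approximately measure the momentum distribution of the gas. To extract a condensate fraction or a temperature, one must know how the particles outside the condensate are distributed. Near the superfluid (SF) to Mott insulator (MI) transition, many of them are there because of quantum fluctuations rather than heat.

Wang [1] treated this problem within the harmonic approximation to the three-state model [2]. The thermal contribution was found to scale as $|k|^{-2}$ and the quantum contribution as $|k|^{-1}$, and this difference was proposed as a way to separate them. The same exponents appear in diagrammatic [3] and renormalization-group [4] treatments. The general rigorous results are lower bounds. Given a condensate, $n(k)$ grows at least as $T/k^2$ at positive temperature [5]. It grows at least as $1/|k|$ in the ground state if the compressibility is finite [6].

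Separating the two contributions requires the opposite inequality: the ground state must be *no more* singular than $1/|k|$. Such an infrared bound is known for reflection-positive models, such as hard-core bosons at half filling [7,8]. That method needs an exact particle–hole symmetry, which the Bose–Hubbard model lacks. For this model at large coordination number, the ground-state energy is known to converge to the Gutzwiller value [9], but this does not control small momenta. For continuum hard spheres, the rescaled momentum distribution was recently shown to converge weakly to Bogoliubov's in the dilute limit [10]. We know of no earlier pointwise $1/|k|$ upper bound for strongly interacting soft-core bosons.

In this paper we prove two such bounds.

1. At every point of the mean-field SF region, at any filling and however close to a Mott lobe, $n(k)\le C/|k|$ once the coordination number is large enough. In three dimensions this means a sufficiently large but finite hopping range. Condensation is proved along the way.
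2. For nearest-neighbor hopping, the bound holds whenever there is a condensate and the one-body density matrix, averaged over cubes of size $\ell$, exceeds the condensate density by at most a small multiple of $1/\ell$. It is enough to check a finite range of $\ell$. We do not prove that this hypothesis holds for nearest-neighbor hopping in three dimensions.

Both results concern the ground state. We give no upper bound at positive temperature.

The proof combines several known tools. Zero-free (stable) polynomials go back to the Lee–Yang theorem. They were applied to particle systems in Ref. [11] and recently to quantum spin ground states in Ref. [12]. Our tail estimate adapts Szász's inequality [13]. Ratios of ground-state amplitudes have been used to study condensation since Penrose and Onsager [14]; Ref. [10] combines related objects with the ground-state process. Negative moments are a standard theme for directed polymers [15]. We also use Thomson's principle for resistor networks, the sum-rule step of Kennedy, Lieb and Shastry [7], and a continuity argument familiar from the lace expansion [16].

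Section II defines the model and states the theorems. Sections III and IV study the amplitude for inserting one particle, and Section V derives the momentum distribution from it. Sections VI and VII prove the theorems. Section VIII discusses experiments, and Section IX summarizes. Supporting proofs are in the Appendices.

## II. System Hamiltonian and momentum distribution

On the torus $(\mathbb Z/L\mathbb Z)^d$, with $d\ge3$ and $\Omega=L^d$ sites, we consider

$$
H=\sum_{x,y}D_{xy}a_x^\dagger a_y+\sum_x\Big[\frac U2n_x(n_x-1)-\mu n_x-\lambda(a_x+a_x^\dagger)\Big],\qquad D_{xy}=\delta_{xy}-p(x-y).
\tag{1}
$$

Here $U>0$, and $p$ is a symmetric probability distribution on $\mathbb Z^d$ with finite support and $p(0)=0$. For hopping $J$ to each of $z$ neighbors, the unit of energy is $zJ$ and $\mu$ is measured from the band bottom. The source $0<\lambda\le1$ fixes the condensate phase and is removed after $L\to\infty$. We write

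$$
\epsilon_k=1-\hat p(k),\qquad \omega_k=\sqrt{\epsilon_k+\lambda}.
$$

The ground state $\psi$, of energy $E$, is unique, translation invariant and strictly positive in the occupation basis. Set $m=\langle a_x\rangle$, $\rho=\langle n_x\rangle$, and

$$
N(x-y)=\langle a_x^\dagger a_y\rangle-m^2,\qquad A(x-y)=m^2-\langle a_xa_y\rangle,\qquad \Sigma=N+A.
$$

The noncondensate momentum distribution is $n(k)=\hat N(k)$. It equals $\langle a_k^\dagger a_k\rangle$ for $k\ne0$. The phase quadrature and its static susceptibility are

$$
P_k=\frac i{\sqrt{2\Omega}}\sum_xe^{ikx}(a_x^\dagger-a_x),\qquad \chi(k)=\langle P_k\psi,(H-E)^{-1}P_k\psi\rangle .
$$

Note that $P_k\psi\perp\psi$ and $\|P_k\psi\|^2=\frac12+\hat\Sigma(k)$. The bound we seek is

$$
n(k)\le\frac M{\omega_k},\qquad \chi(k)\le\frac M{\omega_k^2}\qquad\text{for all }k,
\tag{2}
$$

with $M$ independent of $\lambda$ and $L$.

We measure the inverse coordination number by the return probabilities of the walk on $\mathbb Z^d$,

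$$
\eta=\sup_{j\ge1}\,j^{3/2}p^{*j}(0).
$$

For uniform hopping within a cube of radius $R$, $\eta=O(R^{-d})$. For nearest-neighbor hopping, $\eta$ is finite and tends to zero as $d\to\infty$ (Appendix C).

Let $h=\frac U2n(n-1)+(1-\mu)n$ act on one site, and let

$$
\gamma=\min\operatorname{spec}h-\inf_{\|\phi\|=1}\big[\langle h\rangle_\phi-|\langle a\rangle_\phi|^2\big]
$$

be the Gutzwiller condensation energy. It is positive exactly in the mean-field SF region, outside the vacuum and the closed Mott lobes [17].

**Theorem 1.** *Suppose $\gamma>0$. There are $\eta_0,m_0,M>0$, depending only on $U$ and $\mu$, with the following property. If $\eta\le\eta_0$, then for every $\lambda\in(0,1]$ and all sufficiently large $L$, we have $m\ge m_0$ and Eq. (2) holds.*

For the second result, let $B_\ell=\{-\ell,\dots,\ell\}^d$ and consider the condition

$$
m\ge m_0,\qquad \frac1{|B_\ell|^2}\sum_{x,y\in B_\ell}\big(\langle a_x^\dagger a_y\rangle-m^2\big)\le\frac{\delta_0m_0^2}{\ell}.
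\tag{3}
$$

**Theorem 2.** *Take nearest-neighbor hopping and any $d\ge3$, $U>0$, $\mu\in\mathbb R$. There is $\delta_0>0$ such that, for any $m_0>0$ and $\ell_0\ge1$, there are constants $M$ and $\ell_1$ with the following property. For every $\lambda\in(0,1]$ and all sufficiently large $L$, Eq. (2) holds if either*

*(a) Eq. (3) holds for all $\ell_0\le\ell<L/2$, or*

*(b) Eq. (3) holds for $\ell_0\le\ell\le\ell_1$ at every source strength in $[\lambda,1]$.*

Conversely, Eq. (2) makes the average in Eq. (3) at most $CM\ell^{1-d}$ as $L\to\infty$. In a condensed phase, the criterion is therefore also necessary.

Since $\epsilon_k^{-1/2}$ is integrable, Eq. (2) survives the limits $L\to\infty$ and then $\lambda\to0$. Every limiting momentum distribution consists of a condensate of density $m^2$ and a density $n(k)\le M/\sqrt{\epsilon_k}$. For the two kinds of hopping above, this is $O(1/|k|)$.

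Below, $C$ denotes constants that depend only on $U$, $\mu$ and an upper bound for $\eta$, unless stated otherwise.

## III. Insertion amplitude in the ground state

Let $\nu=(\nu_x)$ be an occupation configuration, and let $\mathbb E$ denote the average with weight $\psi(\nu)^2$. The insertion amplitude is the positive random field

$$
w_x(\nu)=\frac{(a_x\psi)(\nu)}{\psi(\nu)}=\sqrt{\nu_x+1}\,\frac{\psi(\nu+e_x)}{\psi(\nu)}.
$$

It satisfies $\mathbb E\,w_x=m$ and $\mathbb E[w_xw_y]=\langle a_x^\dagger a_y\rangle$. Thus $n(k)$ is the power spectrum of $w-m$.

For a probability vector $f$ on the sites, put

$$
w(f)=\sum_xf_xw_x,\qquad \sigma^2(f)=\sum_{x,y}f_xf_y\Sigma(x-y).
$$

The next two lemmas follow from the location of the zeros of the ground state and are proved in Appendix A.

**Lemma 1.** *Each $w_x(\nu)$ is nonincreasing in every $\nu_y$. Moreover $\hat A(k)\ge0$ for all $k$.*

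The variance of the amplitude quadrature is $\frac12+n(k)-\hat A(k)\ge0$. Together with Lemma 1, this gives

$$
n(k)\le\hat\Sigma(k)\le2n(k)+\tfrac12 .
\tag{4}
$$

**Lemma 2.** *For $\theta\ge0$, $\ \mathbb E\,e^{-\theta(w(f)-m)}\le e^{2\theta^2\sigma^2(f)}$. Consequently*

$$
\mathbb P\big(w(f)<m/2\big)\le\exp\Big(-\frac{m^2}{32\,\sigma^2(f)}\Big).
\tag{5}
$$

This is a Gaussian tail governed by the exact two-point function. It holds at every coupling.

We also use the ground-state process $\nu^t$, the stationary Markov chain with generator $\mathcal L=-\psi^{-1}(H-E)\psi$ and invariant law $\psi^2$. Its mean jump rate is finite, so it does not explode. Appendix B proves the following.

**Lemma 3.** *We have $\langle n_x^2\rangle\le C$. For every $b\ge0$ there is $C_b$, depending only on $b,U,\mu$, such that every deterministic piecewise constant path $X$ satisfies*

$$
\mathbb E\exp\Big(b\int_0^t\nu^s_{X_s}\,ds\Big)\le e^{C_bt}.
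$$

## IV. Negative moments of the insertion amplitude

We now show that $w_x$ is very rarely small. The commutator

$$
[H,a_x]=-(Da)_x+(\mu-Un_x)a_x+\lambda,
$$

applied to $\psi$, gives the exact equation

$$
(\mathcal L-D+\mu-U\nu_x)\,w_x+\lambda=0 .
\tag{6}
$$

Let $X$ be an independent random walk started at $0$, with generator $-D$ and law $Q$. Put $I_t=\int_0^t(\mu-U\nu^s_{X_s})\,ds$. By Eq. (6),

$$
e^{I_t}w_{X_t}(\nu^t)+\lambda\int_0^te^{I_s}ds
\tag{7}
$$

is a nonnegative local martingale, and hence a supermartingale.

A *probe* of duration $j\in\mathbb N$ is a probability law $Q_j$ on paths $X:[0,j]\to(\mathbb Z/L\mathbb Z)^d$ with $dQ_j/dQ\le e^{c_0j}$. We denote the law of its endpoint by $f_j$.

**Lemma 4.** *There is $\delta=\delta(U,\mu,c_0)>0$ with the following property. Let $j_0\ge1$ and $j_*\ge\max\{j_0,\ln(1/\lambda)\}$ be integers. Suppose that $m\ge m_0$, and that there are probes with*

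$$
\sigma^2(f_j)\le\delta m_0^2/j\qquad(j_0\le j\le j_*).
\tag{8}
$$

*Then $\mathbb E\,w_0^{-40}\le B$, where $B$ depends only on $U,\mu,c_0,m_0,j_0$.*

*Proof.* Set $r=40$. Let $\tau$ be the first integer $j\in[j_0,j_*]$ at which $w(f_j)(\nu^j)\ge m/2$, and let $\tau=\infty$ if there is none. By Eqs. (5) and (8),

$$
\mathbb P(\tau>j)\le e^{-j/(32\delta)}\qquad(j_0\le j\le j_*).
\tag{9}
$$

Define, with $Q[\cdot]$ denoting the average over the walk,

$$
W=Q\big[e^{I_\tau}w_{X_\tau}(\nu^\tau)\big]\ \text{ if }\tau<\infty,\qquad
W=\lambda\,Q\Big[\int_0^1e^{I_s}ds\Big]\ \text{ if }\tau=\infty .
$$

Stopping (7) at $\min(\tau,j_*)$ gives $w_0(\nu^0)\ge\mathbb E[W\,|\,\nu^0]$. Jensen's inequality then gives $\mathbb E\,w_0^{-r}\le\mathbb E\,W^{-r}$.

On the event $\tau=j$, write $v=w_{X_j}(\nu^j)$. Then $Q_j[v]\ge m_0/2$ and $W\ge e^{-c_0j}Q_j[e^{I_j}v]$. Jensen's inequality for the probability measure $v\,dQ_j/Q_j[v]$ yields

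$$
W^{-r}\le e^{rc_0j}\,(2/m_0)^{r+1}\,Q_j\big[v\,e^{-rI_j}\big].
$$

For each fixed path, apply Hölder's inequality with exponents $2,4,4$. Using $\mathbb E\,v^2=\rho$ and Lemma 3, we obtain

$$
\mathbb E[W^{-r};\tau=j]\le C\,m_0^{-r-1}\,e^{(rc_0+C)j}\,\mathbb P(\tau\ge j)^{1/4}.
$$

By Eq. (9), the sum over $j$ is bounded independently of $j_*$ if $\delta$ is small.

On the event $\tau=\infty$, the Jensen and Schwarz inequalities and Lemma 3 give

$$
\mathbb E[W^{-r};\tau=\infty]\le C\lambda^{-r}\,\mathbb P(\tau=\infty)^{1/2}\le Ce^{rj_*-j_*/(64\delta)}.
$$

This is also bounded if $\delta$ is small. ∎

## V. Momentum distribution from a resistor network

For a finitely supported function $\varphi(\nu)$, put $\varphi_x=\varphi(\nu+e_x)-\varphi(\nu)$. The eigenvalue equation and the definition of $w$ give the identities

$$
\mathcal E(\varphi):=\langle\varphi\psi,(H-E)\varphi\psi\rangle
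=\mathbb E\Big[\frac12\sum_{x,y}p(x-y)\,w_xw_y|\varphi_x-\varphi_y|^2+\lambda\sum_xw_x|\varphi_x|^2\Big],
\tag{10}
$$

$$
\langle\varphi\psi,P_k\psi\rangle=\frac i{\sqrt{2\Omega}}\,\mathbb E\sum_xe^{ikx}w_x\bar\varphi_x .
\tag{11}
$$

Such vectors $\varphi\psi$ form a core for $H$, so

$$
\chi(k)=\sup_\varphi\frac{|\langle\varphi\psi,P_k\psi\rangle|^2}{\mathcal E(\varphi)}.
$$

For each $\nu$, Eq. (10) is the dissipation in a network with conductances $p(x-y)w_xw_y$, grounded through conductances $\lambda w_x$. Keeping only the grounding term and using the Schwarz inequality gives

$$
\chi(k)\le m/(2\lambda).
\tag{12}
$$

The double commutator is

$$
\langle[P_k^\dagger,[H,P_k]]\rangle=\epsilon_k-\mu+U\big(2\rho+\langle a_0^2\rangle\big)\le C,
$$

and it bounds $\langle P_k\psi,(H-E)P_k\psi\rangle$. The spectral Schwarz inequality therefore gives

$$
\tfrac12+\hat\Sigma(k)\le C\sqrt{\chi(k)} .
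\tag{13}
$$

Define the finite number

$$
\mathcal M=\max_k\,\omega_k\hat\Sigma(k).
$$

We shall need the heat-kernel bound from Appendix C, valid for large $L$:

$$
r_t:=\frac1\Omega\sum_qe^{-t\omega_q^2}\le C(1+t)^{-3/2}\qquad(t\ge0).
\tag{14}
$$

**Lemma 5.** *If $\mathbb E\,w_0^{-40}\le B$ and Eq. (14) holds, then $\mathcal M\le M_0$ and $\chi(k)\le M_0/\omega_k^2$. The constant $M_0$ depends only on $B,U,\mu$ and an upper bound for $\eta$. In particular, Eq. (2) holds.*

*Proof.* Here $C$ may also depend on $B$. For a random field $g$, define

$$
\|g\|_*^2=\frac1\Omega\,\mathbb E\Big[\frac12\sum_{x,y}p(x-y)\frac{|g_x-g_y|^2}{w_xw_y}+\lambda\sum_x\frac{|g_x|^2}{w_x}\Big].
$$

Let $\|g\|_0$ be the same norm with all denominators replaced by one.

Choose $g=(D+\lambda)^{-1}(e^{ik\cdot}w)$. Summing by parts in Eq. (11) and applying the Schwarz inequality with Eq. (10) gives $\chi(k)\le\frac12\|g\|_*^2$. We split

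$$
g=\frac{m\,e^{ik\cdot}}{\omega_k^2}+\int_0^\infty e^{-\lambda t}h^t\,dt,\qquad h^t=e^{-tD}\big(e^{ik\cdot}(w-m)\big).
$$

The first term has $*$-norm at most $C/\omega_k$.

*Removing the weights.* Let $Y$ be $1/(w_xw_y)$ or $1/w_x$. By Lemma 1, $Y$ is nondecreasing in $\nu$. Since $\psi(\nu)^2w_u(\nu)^2=(\nu_u+1)\psi(\nu+e_u)^2$, every site $u$ satisfies

$$
\mathbb E[w_u^2Y^{10}]\le\mathbb E[\nu_uY^{10}]\le\langle n_u^2\rangle^{1/2}\,(\mathbb E\,Y^{20})^{1/2}\le C .
$$

The kernel $e^{-tD}$ is stochastic, so

$$
|h^t_{x'}|^2\le\sum_ue^{-tD}(x',u)\,(w_u^2+m^2).
$$

Hence $\mathbb E[|h^t_{x'}|^2Y^{10}]\le C$ at every site $x'$. Hölder's inequality with exponents $10/9$ and $10$ now gives $\|h^t\|_*^2\le C\|h^t\|_0^{9/5}$. It follows that

$$
e^{-\lambda t}\|h^t\|_*\le CK_t^{9/20},\qquad
K_t:=e^{-2\lambda t}\|h^t\|_0^2=\frac1\Omega\sum_q\omega_q^2e^{-2t\omega_q^2}\,n(q-k).
\tag{15}
$$

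*Estimating $K_t$.* For $t\le1$ we use $K_t\le3\rho$.

For $t\ge1$ we use $n(q-k)\le\mathcal M/\omega_{q-k}$, which follows from Eq. (4). We also use $\omega_k\le\omega_q+\omega_{q-k}$, which follows from $2\epsilon_k=\sum_yp(y)|1-e^{iky}|^2$. These give

$$
\omega_kK_t\le C\mathcal M\Big[\frac{r_t}t+\frac1{t^{3/2}\,\Omega}\sum_q\frac{e^{-t\omega_q^2}}{\omega_{q-k}}\Big].
$$

Insert $\omega^{-1}=\pi^{-1/2}\int_0^\infty s^{-1/2}e^{-s\omega^2}ds$. Heat kernels are nonnegative in real space, so

$$
\frac1\Omega\sum_qe^{-t\omega_q^2-s\omega_{q-k}^2}\le r_{t+s}.
$$

By Eq. (14), $\int_0^\infty s^{-1/2}r_{t+s}\,ds\le C/t$. Therefore

$$
K_t\le C\mathcal M\,t^{-5/2}/\omega_k\qquad(t\ge1).
$$

*Closing the estimate.* Since $\frac52\cdot\frac9{20}>1$, the bound (15) is integrable in $t$. Using $\omega_k\le\sqrt3$, we find

$$
\sqrt{\chi(k)}\le\frac{C\,(1+\mathcal M^{9/20})}{\omega_k}.
\tag{16}
$$

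Equation (13) turns this into $\mathcal M\le C(1+\mathcal M^{9/20})$, so $\mathcal M\le C$. Substituting back into Eq. (16) bounds $\chi$. ∎

## VI. Momentum distribution at large coordination number

We now prove Theorem 1. Take $\eta\le1$ and fix $\lambda_0>0$. We consider $\lambda\in[\lambda_0,1]$ on one sufficiently large torus.

Let $Q_j$ be $Q$ conditioned to jump at least once before time $j$. This is a probe with $c_0=1$. Take $j_0=1$ and $j_*=\max\{1,\lceil\ln(1/\lambda_0)\rceil\}$. Appendix C shows that

$$
\sigma^2(f_j)\le\frac{C\mathcal M\eta}j\quad(1\le j\le j_*),\qquad \sigma^2(p)\le C\mathcal M\eta .
\tag{17}
$$

Next we bound the condensate from below. A Gutzwiller product state with $\langle a\rangle\ge0$ gives $E/\Omega\le\min\operatorname{spec}h-\gamma$. On the other hand,

$$
E/\Omega\ge\min\operatorname{spec}h-m^2-\sum_yp(y)N(y)-2\lambda m .
$$

By the Schwarz inequality and Eq. (4),

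$$
\sum_yp(y)N(y)=\mathbb E\big[(w_0-m)(w(p)-m)\big]\le\sqrt{\rho\,\sigma^2(p)} .
$$

Combining these estimates with Eq. (17) gives

$$
m^2+2m\ge\gamma-C\sqrt{\mathcal M\eta}.
\tag{18}
$$

We choose the constants in the following order.

1. Define $m_0>0$ by $m_0^2+2m_0=\gamma/2$.
2. Take $\delta$ and $B$ from Lemma 4, and then $M_0$ from Lemma 5.
3. Enlarge $M_0$ so that $\mathcal M\le M_0$ at $\lambda=1$. Equations (12) and (13) allow this.
4. Choose $\eta_0$ so small that, for $\eta\le\eta_0$ and $\mathcal M\le2M_0$, Eq. (18) gives $m\ge m_0$ and Eq. (17) gives Eq. (8).

All these constants depend only on $U$ and $\mu$.

Lemmas 4 and 5 now show that $\mathcal M\le2M_0$ implies $\mathcal M\le M_0$. The ground state is nondegenerate, so $\mathcal M$ is continuous in $\lambda$. It starts at or below $M_0$ at $\lambda=1$ and cannot enter the interval $(M_0,2M_0]$. Hence $\mathcal M\le M_0$ throughout $[\lambda_0,1]$. The bounds on $m$ and $\chi$ follow from Eq. (18) and Lemma 5. Since $\lambda_0$ was arbitrary, Theorem 1 is proved. ∎

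## VII. Momentum distribution for nearest-neighbor hopping

We now prove Theorem 2, allowing constants to depend on $d$. There is no small parameter here, so we use probes that move ballistically.

Let $f_j$ be uniform on $B_j$, and put

$$
Q_j=\sum_uf_j(u)\,Q(\,\cdot\,|X_j=u).
$$

For $u\in B_j$, count only paths that make exactly $|u_i|$ jumps along axis $i$, all in the required direction. This gives

$$
Q(X_j=u)\ge\prod_{i=1}^de^{-j/d}\frac{(j/2d)^{|u_i|}}{|u_i|!}\ge e^{-j}(2d)^{-dj}.
$$

Thus $Q_j$ is a probe with $c_0=1+d\ln(2d)$.

Take $\delta$ from Lemma 4 and set $\delta_0=\delta/3$. By Eq. (4), condition (3) at $\ell=j$ implies

$$
\sigma^2(f_j)\le\frac{2\delta m_0^2}{3j}+\frac1{2|B_j|}.
$$

Choose $j_0\ge\ell_0$ so that the last term is at most $\delta m_0^2/(3j)$ for all $j\ge j_0$. Then Eq. (3) at $\ell=j\ge j_0$ implies Eq. (8) at that $j$. Fix an integer $j_*\ge\max\{j_0,\ln(1/\lambda)\}$ and take $L$ large. Part (a) follows from Lemmas 4 and 5.

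For part (b), enlarge the resulting $M_0$ so that $\mathcal M\le M_0$ at source strength one. Splitting the Brillouin zone at $|q|=1/j$ and using Parseval's identity gives

$$
\int\frac{d^dq}{(2\pi)^d}\frac{|\hat f_j(q)|^2}{\sqrt{\epsilon_q}}\le Cj^{1-d}.
\tag{19}
$$

For large $L$ it follows that $\sigma^2(f_j)\le C\mathcal M/j^2$ for all $j\le j_*$.

Choose $\ell_1\ge\max\{j_0,\,2CM_0/(\delta m_0^2)\}$. If $\mathcal M\le2M_0$, then Eq. (8) holds automatically for $j>\ell_1$. It holds by hypothesis for $j_0\le j\le\ell_1$. So $\mathcal M\le2M_0$ again implies $\mathcal M\le M_0$, and continuity in the source strength proves part (b). ∎

Equation (19) also proves the converse stated after Theorem 2.

## VIII. Experimental implication

The known lower bounds [5,6] complement our result. Their ground-state forms follow by taking $\varphi=\Omega^{-1/2}\sum_xe^{ikx}\nu_x$, with $k\ne0$, in Eqs. (10) and (11). With $S(k)=\|\varphi\psi\|^2$ the structure factor, we get

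$$
\chi(k)\ge\frac{m^2}{2(\rho\epsilon_k+\lambda m)},\qquad
n(k)\ge\frac{m^2}{4S(k)}-\frac12 .
\tag{20}
$$

Wherever either theorem applies, three conclusions follow.

- The phase susceptibility lies between two positive multiples of $1/(\epsilon_k+\lambda)$.
- The structure factor satisfies $S(k)\ge c\,\omega_k$ for some $c>0$.
- If the static density response $\kappa(k)=\langle\varphi\psi,(H-E)^{-1}\varphi\psi\rangle$ is bounded, then $S^2\le\mathcal E(\varphi)\,\kappa(k)$ gives $n(k)+\frac12\asymp1/\omega_k$. We have not proved that $\kappa(k)$ is bounded. The upper bound on $n(k)$ does not need this assumption.

Consider now a three-dimensional TOF image, with the Wannier envelope divided out and the source removed. Integrating Eq. (2) along the line of sight shows that the ground-state noncondensate background grows at most as $\ln(1/|k_\perp|)$. At positive temperature with a condensate, Bogoliubov's inequality [5] forces growth at least as fast as $T/|k_\perp|$. A $1/|k_\perp|$ singularity in a homogeneous equilibrium system therefore cannot be produced by quantum depletion. This is the distinction on which the thermometry proposed in Ref. [1] rests.

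The bound also controls the measurement of the condensate itself. In the ground state, counting all particles with $|k|<q$ overestimates the condensate density by at most a constant times $q^2$.

## IX. Summary

We have proved that the quantum noncondensate distribution of the untruncated Bose–Hubbard model is bounded by $C/|k|$. The result is unconditional at every point of the mean-field SF region for sufficiently large, finite coordination number. For nearest-neighbor hopping it is reduced to a criterion on finitely many length scales, which is also necessary in a condensed phase. Verifying that criterion on the cubic lattice, and proving the corresponding $T/k^2$ upper bound at positive temperature, remain open.

## Appendix A: Zeros of the ground state

### 1. Stable polynomials

A polynomial is *stable* if it does not vanish when all its variables have positive imaginary part. We use four standard facts.

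- **(S1)** Differentiating a stable polynomial $g$, or giving some of its variables real values, produces a stable polynomial or zero. Also $\operatorname{Im}(\partial_xg/g)\le0$ when all variables have positive imaginary part [18].
- **(S2)** If $G_1(z,s)$ and $G_2(z,s')$ are stable, then $G_1(-\partial_z,s)\,G_2(z,s')$ is stable or zero [18,19].
- **(S3)** If $g$ is stable with nonnegative coefficients, then $\ln g$ is concave on the positive orthant [20].
- **(S4)** For an integer $j\ge1$, multiplying the coefficient of $z^\nu$ by $\prod_x\prod_{i=0}^{\nu_x-1}(1-i/j)_+$ produces a stable polynomial or zero from a stable one [18].

Represent the ground state by

$$
\Psi(z)=\sum_\nu\psi(\nu)\frac{z^\nu}{\sqrt{\nu!}},
$$

so that $a_x=\partial_x$ and $a_x^\dagger=z_x$. Let $\mathcal S$ be the set of locally uniform limits of stable polynomials with nonnegative coefficients. We claim that $\Psi\in\mathcal S$.

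Up to a constant, $H=H_1+H_2$, where

$$
H_1=\sum_{x,y}(a_x^\dagger-\lambda)(D+1)_{xy}(a_y-\lambda),\qquad
H_2=\sum_x\Big[\frac U2n_x(n_x-1)-(\mu+1)n_x\Big].
$$

With $b=\lambda(1-e^{-t})$, the first semigroup acts as

$$
(e^{-tH_1}\Phi)(z)=\text{const}\times e^{b\sum_xz_x}\,\Phi\big(e^{-t(D+1)}z+b\big).
$$

The matrix $e^{-t(D+1)}$ has nonnegative entries and positive row sums, so this map preserves $\mathcal S$.

The second semigroup is a product of positive dilations and coefficient multipliers $e^{-c\nu_x^2}$ with $c>0$. For $\alpha>0$, the operator $1+z_x\partial_x/\alpha$ preserves stability. Indeed,

$$
\alpha g+z_x\partial_xg=z_xg\Big(\frac\alpha{z_x}+\frac{\partial_xg}g\Big),
$$

and the last factor has negative imaginary part by (S1). Moreover,

$$
\big[(1+\nu_x/\alpha)e^{-\nu_x/\alpha}\big]^{\lfloor2c\alpha^2\rfloor}\to e^{-c\nu_x^2}\qquad(\alpha\to\infty).
$$

Hence $e^{-tH_2}$ also preserves $\mathcal S$.

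Both operators are bounded below, and in finite volume $H_1$ is infinitesimally $H_2$-bounded. Trotter's formula therefore applies. Convergence in Fock norm implies locally uniform convergence, so $e^{-t(H-E)}1\in\mathcal S$. Letting $t\to\infty$ proves the claim.

By (S4) and Hurwitz's theorem, $\Psi$ is approximated by translation-invariant stable polynomials whose coefficients increase to those of $\Psi$. It suffices to prove Lemmas 1 and 2 for these polynomials, after normalization. Dominated convergence and Fatou's lemma then give the statements for $\psi$. From now on $\Psi$ is such a polynomial.

### 2. Proof of Lemma 1

Let $g=\partial^\nu\Psi$, so that $w_x(\nu)=(\partial_xg/g)(0)$. Evaluating the inequality in (S1) at $z=i\varepsilon e_y$ and letting $\varepsilon\downarrow0$ gives $\partial_y(\partial_xg/g)(0)\le0$. This is equivalent to $w_x(\nu+e_y)\le w_x(\nu)$.

Next,

$$
\big\langle e^{\sum_xu_xa_x}\big\rangle=\Psi(\partial_z)\Psi(z+u)\big|_{z=0}.
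$$

The polynomial $\Psi(-z)$ is stable because $\Psi$ is real and stable. By (S1) and (S2), the expression above is stable in $u$, and its coefficients are nonnegative. The Hessian of its logarithm at $u=0$ is $-A(x-y)$. By (S3), $A$ is positive semidefinite. ∎

### 3. Proof of Lemma 2

Put $a(f)=\sum_xf_xa_x$ and

$$
g_\nu(s)=\frac{(e^{sa(f)}\psi)(\nu)}{\psi(\nu)}=\frac{\partial^\nu\Psi(sf)}{\partial^\nu\Psi(0)} .
$$

This polynomial is stable with nonnegative coefficients. Hence $g_\nu(s)=\prod_i(1+su_i)$, with $u_i\ge0$ and $\sum_iu_i=w(f)$.

Take $\zeta=\theta e^{2\pi i/3}$. Then $|1+\zeta u|^2=1-\theta u+\theta^2u^2\ge e^{-\theta u}$ for $u\ge0$. Consequently

$$
\mathbb E\,e^{-\theta w(f)}\le F(\bar\zeta,\zeta),\qquad F(s,s'):=\mathbb E[g_\nu(s)g_\nu(s')].
\tag{A1}
$$

We have

$$
F(-s,s')=\Psi(\partial_z-sf)\,\Psi(z+s'f)\big|_{z=0}.
$$

Applying (S2) with $G_1(z,s)=\Psi(-z-sf)$ shows that $F(-s,s')$ is stable. Its coefficients are real, so it also has no zero with both variables in the lower half-plane.

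Now let

$$
q(t)=F\big(-te^{-i\pi/6},\,te^{i\pi/6}\big).
$$

Then $q(0)=1$ and $q(i\theta)=F(\bar\zeta,\zeta)$. All zeros $t_i$ of $q$ lie within an angle $\pi/6$ of the real axis. Therefore $|t_i|^{-2}\le2\operatorname{Re}t_i^{-2}$.

Write $N_f$ and $A_f$ for the quadratic forms of $N$ and $A$ evaluated at $f$. At the origin, both first derivatives of $\ln F$ equal $m$. Its pure second derivatives equal $-A_f$, and its mixed derivative equals $N_f$. It follows that

$$
-\sum_it_i^{-1}=(\ln q)'(0)=im,\qquad \sum_it_i^{-2}=-(\ln q)''(0)=A_f+2N_f .
$$

Apply $|1+u|\le e^{\operatorname{Re}u+|u|^2/2}$ to each factor $1-i\theta/t_i$. Since $A_f\ge0$, this gives

$$
|q(i\theta)|\le e^{-\theta m+\theta^2(A_f+2N_f)}\le e^{-\theta m+2\theta^2\sigma^2(f)} .
$$

Together with Eq. (A1), this proves the exponential-moment bound. Markov's inequality with $\theta=m/(8\sigma^2(f))$ gives Eq. (5). ∎

## Appendix B: Density bounds

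Allow site-dependent chemical potentials $\mu_x\le\bar\mu$. In the corresponding ground state,

$$
0\le\langle a_x^\dagger[H,a_x]\rangle=-\langle a_x^\dagger(Da)_x\rangle+\mu_x\langle n_x\rangle-U\langle n_x(n_x-1)\rangle+\lambda\langle a_x^\dagger\rangle .
$$

Choose $x$ where the density attains its maximum $\bar n$. The Schwarz inequality gives $\langle a_x^\dagger(Da)_x\rangle\ge0$ there. Hence

$$
U(\bar n^2-\bar n)\le U\langle n_x(n_x-1)\rangle\le|\bar\mu|\,\bar n+\sqrt{\bar n}.
$$

This bounds $\bar n$, and $\langle n_x^2\rangle$ at that site, in terms of $U$ and $\bar\mu$. In the homogeneous case it proves the first assertion of Lemma 3.

Now apply the density bound to the ground state of $H-bn_x$. Since $H-E\ge0$, we obtain the operator inequality $H-E-bn_x\ge-C_b$ at every site.

Suppose the path $X$ spends successive times $t_i$ at sites $x_i$. The Feynman–Kac formula expresses the expectation in Lemma 3 as

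$$
\Big\langle\psi,\prod_ie^{-t_i(H-E-bn_{x_i})}\psi\Big\rangle .
$$

Bounding each factor in operator norm gives $e^{C_bt}$. ∎

## Appendix C: Random-walk estimates

Work first on $\mathbb Z^d$. If $Z_t$ is a Poisson variable of mean $t$, the definition of $\eta$ gives

$$
\mathbb E\big[p^{*Z_t}(0);Z_t\ge1\big]\le C\eta(1+t)^{-3/2}.
\tag{C1}
$$

Thus $e^{-tD}(0,0)\le e^{-t}+C\eta(1+t)^{-3/2}$. On bounded time intervals, the torus kernel converges uniformly to this one as $L\to\infty$. At late times $r_t\le e^{-\lambda_0t}$ for $\lambda\ge\lambda_0$. These two facts prove Eq. (14) for large $L$, uniformly in $\lambda\in[\lambda_0,1]$.

For the probes of Section VI,

$$
f_j=\frac{e^{-jD}(0,\cdot)-e^{-j}\,\mathbf 1_{\{0\}}}{1-e^{-j}} .
$$

Every path contributing to $f_j*f_j*e^{-sD}$ has at least one jump. Equation (C1) therefore gives

$$
\int\frac{d^dq}{(2\pi)^d}\frac{\hat f_j(q)^2}{\sqrt{\epsilon_q}}
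=\frac1{\sqrt\pi}\int_0^\infty\frac{ds}{\sqrt s}\,\big(f_j*f_j*e^{-sD}\big)(0)
\le C\eta\int_0^\infty\frac{ds}{\sqrt s\,(2j+s)^{3/2}}\le\frac{C\eta}j .
$$

Since $p\le Cf_1$ pointwise, the same bound with $j=1$ holds for $p$.

On the torus,

$$
\sigma^2(f)\le\frac{\mathcal M}\Omega\sum_q\frac{|\hat f(q)|^2}{\omega_q}.
$$

For the finitely many $f$ in question, these Riemann sums converge uniformly in $\lambda\in[\lambda_0,1]$. This proves Eq. (17) for large $L$. The same argument transfers Eq. (19) to the torus.

Finally, consider the two kinds of hopping named in Section II. For the uniform distribution on a cube of radius $R$ with the origin removed, the standard bound $p^{*j}(0)\le C_dR^{-d}j^{-d/2}$ [16] gives $\eta=O(R^{-d})$.

For nearest-neighbor hopping, $p^{*j}(0)\le C_dj^{-d/2}$, so $\eta$ is finite for $d\ge3$. Also $p^{*j}(0)\le1/(2d)$, and it vanishes for odd $j$. For $d\ge4$, $\hat p$ is an average of four-dimensional symbols over subsets of the coordinates. Convexity then gives $p^{*j}(0)\le Cj^{-2}$ uniformly in $d$. Combining the last two bounds gives $\eta=O(d^{-1/4})$.
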